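# Quantum Brauer groups of bosonized Nichols algebras are reductive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=\mathfrak B(V)\#K$ be the bosonization of a finite-dimensional Nichols algebra by a semisimple Hopf algebra, over an algebraically closed field of characteristic zero. We prove that the quantum Brauer group $\mathrm{BQ}(k,H)$ is a reductive algebraic group, and that the image of the Hopf automorphism group of $\mathfrak B(V)$ is a Levi subgroup. We describe the roots by the defining relations of $\mathfrak B(V)$ and the Bruhat cells by the Weyl groupoid. This gives the root datum and the Bruhat decomposition of $\mathrm{BQ}(k,H)$ for every finite-dimensional pointed Hopf algebra with abelian group of group-likes. The main tool is a compactness theorem for Lagrangian algebras, valid for all finite-dimensional Hopf algebras.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $0$. The quantum Brauer group $\mathrm{BQ}(k,H)$ of a finite-dimensional Hopf algebra $H$ is the Brauer group of its category of Yetter–Drinfeld modules [CVZ]. By [DN], with a complete proof in [SY],
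$$\mathrm{BQ}(k,H)\cong \mathrm{BrPic}(\mathrm{Rep}\,H)\cong \mathrm{Aut}^{\rm br}(\mathcal Z(\mathrm{Rep}\,H)).$$
This is an affine algebraic group [DEN]. The basic problem is to compute it.

### Previous results

Van Oystaeyen and Zhang [VZ] mapped the Hopf automorphism group of $H$ to $\mathrm{BQ}(k,H)$ and found the kernel. Femić [Fe] studied the analogous map for the braided factor of a Radford biproduct, in order to obtain subgroups of $\mathrm{BQ}$ for a family $H(m,n,d)$.

For non-semisimple $H$, the principal complete computations are these.

* Bontea and Nikshych [BN] found $\mathrm{PSp}_{2n}\times\mathbb Z/2$ for $\Lambda(k^n)\#k[\mathbb Z/2]$.
* Davydov, Etingof and Nikshych [DEN] treated $u_q(\mathfrak g)$ and $u_q(\mathfrak b)$, under coprimality and size conditions on the order of $q$. There the group is built from $\mathrm{Aut}(\mathfrak g)$, whose action comes from the quantum Frobenius map.

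Supergroup algebras and Taft algebras were studied in [Mo] and [FMM]. Lentner and Priel [LP] suggested that there should be a Bruhat-like decomposition in general, built from autoequivalences of $\mathrm{Rep}\,H$, autoequivalences of $\mathrm{Rep}\,H^*$, and partial dualizations. To my knowledge, no general structure theorem was known.

### New results

A closed subgroup $P\subset G$ is *parabolic* if $G/P$ is complete. We call $G$ *reductive* if its identity component $G^0$ is.

**Theorem A.** *Let $H$ be any finite-dimensional Hopf algebra. There is a finite tensor category $\mathcal C$, Morita equivalent to $\mathrm{Rep}\,H$, such that the image of $\mathrm{Aut}_\otimes(\mathcal C)$ in $\mathrm{BQ}(k,H)$ is parabolic. Hence every element of $\mathrm{BQ}(k,H)^0$ is conjugate to one induced by a tensor autoequivalence of $\mathcal C$.*

For the other theorems, let $K$ be a semisimple Hopf algebra and $\mathcal A={}^K_K\mathcal{YD}$. Let $V=V_1\oplus\dots\oplus V_\theta\in\mathcal A$, with each $V_i$ simple, and assume that $\mathfrak B(V)=TV/I$ is finite-dimensional. Put
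$$H=\mathfrak B(V)\#K,\qquad G=\mathrm{BQ}(k,H),\qquad \mathfrak g=\mathrm{Lie}\,G.$$
The Hopf automorphism group of $\mathfrak B(V)$ in $\mathcal A$ is $\mathrm{Aut}_{\mathcal A}(V)$, a product of general linear groups. Let $M\subset G$ be its image. Let $T\subset M$ be the image of the torus $\mathbb G_m^\theta$ scaling the $V_i$, and let $\rho:\mathbb G_m\to T$ be the scalar action on $V$.

**Theorem B.**

1. *$G$ is reductive, with maximal torus $T$ of dimension $\theta$.*
2. *The images $P^+$ and $P^-$ of $\mathrm{Aut}_\otimes(\mathrm{Rep}\,H)$ and $\mathrm{Aut}_\otimes(\mathrm{Rep}\,H^*)$ are parabolic. Their identity components are opposite, with common Levi subgroup $M=Z_{G^0}(\rho)$. In particular they generate $G^0$.*
3. *The kernel of $\mathrm{Aut}_{\mathcal A}(V)\to M$ consists of the automorphisms of $V$ given by central group-like elements of $D(K)$.*

Give $V_i$ the degree $\alpha_i$, the $i$-th basis vector of $\mathbb Z^\theta$. Let $\mathrm{Rel}=I/(VI+IV)\in\mathcal A$ be the space of minimal relations. Write $\mathrm{Rel}_d$ for its part of total degree $d$, and $\mathfrak g_d$ for the $\rho$-weight spaces of $\mathfrak g$.

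**Theorem C.** *For $d\geq1$ there is a $\mathbb G_m^\theta$-equivariant exact sequence*
$$0\to\mathfrak g_{-d}\to \mathrm{Hom}_{\mathcal A}(\mathrm{Rel}_d,k)\to\mathrm{Hom}_{\mathcal A}(\mathrm{Rel}_{d+1},V).$$
*So if $\mathrm{Hom}_{\mathcal A}(\mathrm{Rel},V)=0$, the roots of $G^0$ are*

* *$\alpha_i-\alpha_j$, for $i\ne j$ with $V_i\cong V_j$;*
* *$\pm\beta$, where $\beta$ is the degree of a copy of the unit object in $\mathrm{Rel}$.*

Write $\mathcal Z(V)=\mathcal Z(\mathrm{Rep}\,H)$. It is the category of Yetter–Drinfeld modules over $\mathfrak B(V)$ in $\mathcal A$ [Be]. Therefore $\varphi\in\mathrm{Aut}^{\rm br}(\mathcal A)$ and an isomorphism $\iota:\varphi(V)\to V'$ give a braided equivalence $F_{\varphi,\iota}:\mathcal Z(V)\to\mathcal Z(V')$.

Let $\Sigma\subset\mathbb Z^\theta$ be the generalized root system of $\mathfrak B(V)$. Each ordered basis $b$ of simple roots of $\Sigma$ determines a reflected tuple $V^b$, and an equivalence $\Omega_b:\mathcal Z(V)\to\mathcal Z(V^b)$ composed of partial dualizations (see §7).

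**Theorem D.** *The normalizer $N=N_G(T)$ consists exactly of the elements $\Omega_b^{-1}F_{\varphi,\iota}$, where $\iota$ is a direct sum of isomorphisms $\varphi(V_i)\to V_i^b$. This gives a bijection*
$$N/T\ \longleftrightarrow\ \{(b,\varphi):\ \varphi(V_i)\cong V_i^b\text{ for all }i\}$$
*and an isomorphism*
$$Z_G(T)/T\cong\{\varphi\in\mathrm{Aut}^{\rm br}(\mathcal A):\ \varphi(V_i)\cong V_i\text{ for all }i\}.$$
*The group $N$ preserves the positive definite form $\sum_{\beta\in\Sigma}\beta(x)\beta(y)$ on cocharacters of $T$.*

Thus $G=\bigsqcup_{w\in N/T}BwB$ for a Borel subgroup $B\supset T$. This is a decomposition of the kind proposed in [LP], relative to the finite group $\mathrm{Aut}^{\rm br}(\mathcal A)$. Theorem B(3) gives the character lattice, Theorem C gives the roots, and the invariant form gives the coroots.

**Corollary E.** *Let $H'$ be a finite-dimensional pointed Hopf algebra with abelian group of group-likes $\Lambda$ and infinitesimal braiding $V$. Then $\mathrm{BQ}(k,H')$ is the group $G$ of Theorems B–D for $K=k\Lambda$. Moreover:*

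* *the list of roots in Theorem C applies;*
* *$X^*(T)=\{\sum a_i\alpha_i:\bigotimes V_i^{\otimes a_i}\cong k\}$;*
* *$\mathrm{Aut}^{\rm br}(\mathcal A)$ is the finite orthogonal group $O(\Lambda\oplus\widehat\Lambda)$.*

*Proof.* By [An, AG], $H'$ is a cocycle deformation of $\mathfrak B(V)\#k\Lambda$, so the two centers are equivalent. The vanishing of $\mathrm{Hom}_{\mathcal A}(\mathrm{Rel},V)$ is [AKM, Theorem 6.3]. The lattice follows from Theorem B(3), and the last statement is in [ENO2]. ∎

Section 8 gives examples, including a Hopf algebra of dimension 81 with quantum Brauer group $G_2\times\mathbb Z/2$. I do not know whether $\mathrm{BQ}(k,H)$ is reductive for every finite-dimensional $H$.

### Method

We prove that $G/P^\pm$ is complete without first constructing any elements of $G$. The space $G/P^+$ is an orbit of Lagrangian algebras, a relative of the categorical Lagrangian Grassmannians of [NR, BN]. Limits of Lagrangian algebras exist by a spectral norm argument borrowed from non-archimedean geometry [BGR]. They stay in the orbit because $H$ has no proper degeneration as a quasi-Hopf algebra. The analogous closed-orbit property of Nichols algebras among braided Hopf algebras is due to Meir [Me].

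## 2. Quoted results

In §§2–3, $H$ is any Hopf algebra of finite dimension $n$. Put $D=D(H)$, $\mathcal Z=\mathrm{Rep}\,D$ and $G=\mathrm{Aut}^{\rm br}(\mathcal Z)$.

**(Q1) Twisted isomorphisms** [NS, Theorem 2.2], [DEN, §3]. Every tensor equivalence between representation categories of finite-dimensional quasi-Hopf algebras is given by a pair $(\alpha,J)$, consisting of an algebra isomorphism and a twist.

The twisted automorphisms of $H$ form an affine algebraic group $\mathrm{TAut}(H)$, and $\mathrm{Aut}_\otimes(\mathrm{Rep}\,H)$ is its quotient by the inner ones. Likewise $G$ is a quotient of the group $\widetilde G$ of braided twisted automorphisms of $D$. The maps from $\mathrm{TAut}(H)$ and $\mathrm{TAut}(H^*)$ to $G$ are algebraic, by the formulas of [MO]. Monoidal automorphisms of $\mathrm{id}_{\mathcal Z}$ are central group-likes of $D$, so there are finitely many.

**(Q2) Simple algebras** [CSZ, Theorem 7.1]. An algebra in a finite tensor category with no nonzero nilpotent ideal is a finite product of simple algebras.

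**(Q3) Lagrangian algebras** [SY, Theorems A, C and §2]. A *Lagrangian algebra* is a simple commutative algebra $L\in\mathcal Z$ of dimension $n$. Its module category $\mathcal Z_L$ is a finite tensor category Morita equivalent to $\mathrm{Rep}\,H$.

Two Lagrangian algebras lie in one $G$-orbit exactly when their module categories are tensor equivalent. A braided equivalence carries one to the other exactly when it is induced by such a tensor equivalence. In particular the stabilizer $P_L$ is the image of $\mathrm{Aut}_\otimes(\mathcal Z_L)\to G$, and this map has finite kernel. For $L_H=\mathrm{Coind}_H^Dk$ we have $\mathcal Z_{L_H}\simeq\mathrm{Rep}\,H$.

The Frobenius–Perron dimension of $X\in\mathcal Z_L$ is $(\dim X)/n$ [EGNO, Lemma 6.2.4]. It is rational, hence an integer. So $\mathcal Z_L$ is the representation category of a quasi-Hopf algebra [EGNO, Proposition 6.1.14].

**(Q4) Ocneanu rigidity** [ENO1, §2]. A fusion category has no nontrivial formal deformation, and has finitely many tensor autoequivalences up to isomorphism.

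## 3. Limits of Lagrangian algebras

Let $\mathbb E=k((t^{\mathbb R}))$ be the field of Hahn series, with valuation ring $\mathbb E^\circ$. It is algebraically closed and spherically complete. Its residue field is $k$, and $|\mathbb E^\times|=\mathbb R_{>0}$. Hence every finite-dimensional normed $\mathbb E$-space has an orthonormal basis [BGR, §2.4.4].

**Lemma 3.1.** *Let $A$ be a simple commutative algebra in $\mathrm{Rep}(D\otimes\mathbb E)$. Some basis of $A$ spans a $D$-stable $\mathbb E^\circ$-subalgebra $A^\circ$ whose reduction $\bar A$ is a simple commutative algebra in $\mathcal Z$.*

*Proof.* Choose a submultiplicative non-archimedean norm $\|\cdot\|$ on $A$. For a finite-dimensional $D$-stable $k$-subspace $X\subset A$, put
$$\|X\|=\max_{x\in X}\|x\|,\qquad \nu(X)=\lim_{r\to\infty}\|X^r\|^{1/r}.$$
Here products of subspaces mean $k$-spans of products.

The $R$-matrix of $D$ is defined over $k$. So commutativity of $A$ gives $XY=YX$ for any two such subspaces. Therefore $(XY)^r=X^rY^r$ and $(X+Y)^r=\sum_iX^iY^{r-i}$, which yields
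$$\nu(XY)\le\nu(X)\nu(Y),\qquad \nu(X+Y)=\max(\nu(X),\nu(Y)),\qquad \nu(X^r)=\nu(X)^r.$$

Put $|a|=\nu(Da)$. Since $D(ab)\subset(Da)(Db)$, this is a submultiplicative non-archimedean $\mathbb E$-seminorm. It satisfies $|1|=1$, $|da|\le|a|$ for $d\in D$, and $\nu(X)=\max_{x\in X}|x|$. Its kernel is a proper $D$-stable ideal, hence zero. So the unit ball $A^\circ$ is a $D$-stable subalgebra spanned by an orthonormal basis.

If $|a|=1$, then $\nu((Da)^r)=1$ for all $r$. Thus $(Da)^r$ has nonzero image in $\bar A$. It follows that $\bar A$ has no nonzero nilpotent $D$-stable ideal. By (Q2) it is a product of simple algebras.

Let $\bar e$ be the unit of one factor. It is a central $D$-invariant idempotent. Since $\mathbb E^\circ$ is henselian, it lifts to an idempotent $e\in A^\circ$. Nakayama's lemma gives $eA^\circ(1-e)=(1-e)A^\circ e=0$, so $e$ is central.

In the convolution algebra $\mathrm{Hom}_k(D,A^\circ)$, the maps $d\mapsto de$ and $d\mapsto\varepsilon(d)e$ are commuting idempotents with the same reduction. They are therefore equal, so $e$ is $D$-invariant. Simplicity of $A$ forces $e=1$. ∎

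Let $\mathcal Y$ be the affine variety of all structures on $k^n$ of a commutative algebra in $\mathcal Z$. A point consists of a $D$-action, a product and a unit. The group $\Gamma=\mathrm{GL}_n\times\widetilde G$ acts on $\mathcal Y$, and its orbits correspond to $G$-orbits of isomorphism classes. The stabilizer of $L$ in $\Gamma$ maps onto $P_L$. So $P_L$ is closed, and there is a surjective morphism $\Gamma L\to G/P_L$.

**Proposition 3.2.** *Let $L$ be Lagrangian. Suppose that every Lagrangian algebra in $\overline{\Gamma L}$ lies in $\Gamma L$. Then $P_L$ is parabolic.*

*Proof.* We must extend a given $k((t))$-point of $G/P_L$ over $k[[t]]$. Lift it to an $\mathbb E$-point $A$ of $\Gamma L$. The algebra $L\otimes\mathbb E$ is simple, by Burnside's theorem applied to the action of $D$ and of left and right multiplications. Hence $A$ is simple.

After a change of basis, Lemma 3.1 makes $A$ an $\mathbb E^\circ$-point of $\overline{\Gamma L}$ with Lagrangian special fibre. By hypothesis this fibre lies in the open subset $\Gamma L$, so the whole $\mathbb E^\circ$-point does. Our point of $G/P_L$ therefore extends over $\mathbb E^\circ$. It extends over $k[[t]]$ because $\mathbb E^\circ\cap k((t))=k[[t]]$. ∎

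**Proof of Theorem A.** Choose a Lagrangian algebra $L$ whose $\Gamma$-orbit has minimal dimension. Orbits in the boundary of $\Gamma L$ have smaller dimension, so Proposition 3.2 applies. Take $\mathcal C=\mathcal Z_L$ and use (Q3). Finally, every element of $G^0$ lies in a Borel subgroup, and every Borel subgroup is conjugate into $P_L$. ∎

## 4. Bosonized Nichols algebras do not degenerate

From now on $H=\mathfrak B(V)\#K=\bigoplus_{i\ge0}H_i$, with $H_0=K$. Among graded Hopf algebras with degree-zero part $K$, the bosonized Nichols algebras are characterized by the following property.

**(N)** *The algebra is generated in degrees $0$ and $1$, and for $m\geq 1$ the component $H_m\to H_1^{\otimes m}$ of the iterated coproduct is injective.*

Property (N) passes to $H^*$ and to co-opposites. It is unaffected by a twist of degree zero, which only conjugates the iterated coproduct by an invertible element of degree zero. It also implies $\mathrm{rad}(H)^i=H_{\ge i}$.

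**Proposition 4.1.** *If $L_0\in\overline{\Gamma L_H}$ is Lagrangian, then $\mathcal Z_{L_0}\simeq\mathrm{Rep}\,H$ as tensor categories.*

*Proof.* Let $O=k[[t]]$, and let $\mathbb F$ be an algebraic closure of $k((t))$. Choose an $O$-point $L$ of $\mathcal Y$ with special fibre $L_0$ and generic fibre in $\Gamma L_H$. Write $\mathcal Z_{L_0}=\mathrm{Rep}\,Q_0$ for a quasi-Hopf algebra $Q_0$.

We write $\sim$ for isomorphism up to twist. By the Nullstellensatz, quasi-bialgebras over $k$ that satisfy $\sim$ over $\mathbb F$ already satisfy it over $k$. We must show $Q_0\sim H$.

*Step 1: a family of quasi-Hopf algebras.* Consider the category of finitely generated modules over the smash product $L\#D$. It is monoidal under $\otimes_L$, which is right exact and commutes with base change. Lift the regular $Q_0$-module to a projective generator $P$ of this category. Then $Q=\mathrm{End}(P)^{\rm op}$ is $O$-free with reduction $Q_0$.

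Under Morita equivalence, $\otimes_L$ is given by the $(Q,Q\otimes_OQ)$-bimodule $\mathrm{Hom}(P,P\otimes_LP)$. This bimodule is $O$-free, because $P$ is projective over $L$. Its reduction is $Q_0\otimes Q_0$. By Nakayama's lemma it is free of rank one over $Q\otimes_OQ$.

A lift of the generator defines a coproduct on $Q$. The unit object defines a counit, and the associativity constraint defines an associator. After the usual normalization, $Q$ is a quasi-bialgebra over $O$ deforming $Q_0$.

A formal quasi-bialgebra deformation of a quasi-Hopf algebra has an antipode [Dr, Theorem 1.6], so $Q$ is quasi-Hopf. By (Q1), $Q_{\mathbb F}\sim H_{\mathbb F}$.

*Step 2: the generic radical filtration.* Put $Q^i=Q\cap\mathrm{rad}(Q_{\mathbb F})^i$. These ideals are direct summands of the $O$-module $Q$, and they are stable under the antipode. We have
$$Q^iQ^j\subset Q^{i+j},\qquad \Delta(Q^m)\subset\sum_iQ^i\otimes Q^{m-i},\qquad \varepsilon(Q^1)=0.$$
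Indeed, these statements hold over $\mathbb F$, since twisting preserves ideals, and the submodules on the right are saturated.

So $\mathrm{gr}\,Q$ is an $O$-free graded quasi-bialgebra whose associator has degree zero. Its degree-zero part $S=Q/Q^1$ is quasi-Hopf. Over $\mathbb F$, $\mathrm{gr}\,Q$ is a twist of $H$ by an element of degree zero.

*Step 3: the special fibre $S_0$ is semisimple.* We use the Larson–Radford trace in its categorical form (compare [BT]). For a finite-dimensional quasi-Hopf algebra $S'$, let $X$ be the regular module of $D(S')$. Let $\tau(S')$ be the scalar
$$\mathbf 1\to X\otimes X^*\xrightarrow{\ c\ }X^*\otimes X\to\mathbf 1 .$$
It is invariant under twisting, because $X$ is the sum of the projective covers of the simple objects, with their Frobenius–Perron dimensions as multiplicities.

The double is given by polynomial formulas in the structure tensors and the inverses of the antipode and associator [HN]. Hence $\tau(S)$ is defined in $O$ and commutes with base change. Since $S_{\mathbb F}\sim K_{\mathbb F}$, we get $\tau(S)=\tau(K)\in k$, and so $\tau(S_0)=\tau(K)$.

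Now $\tau(K)$ is a Gauss sum of the modular category $\mathcal A$, so it is nonzero [EGNO, §8.15]. Thus the unit of $\mathcal Z(\mathrm{Rep}\,S_0)$ is a summand of the projective object $X\otimes X^*$. The forgetful functor preserves projectives, so $S_0$ is semisimple.

By (Q4), $S\sim S_0\otimes O$. Comparing generic fibres gives $S_0\sim K$. Twists of $S$ lift to $Q$, since $Q^1$ is nilpotent. After twisting $Q$ we may therefore assume that $S=K\otimes O$, with trivial associator.

*Step 4: $\mathrm{gr}\,Q$ is constant.* Now $\mathrm{gr}\,Q$ is a graded Hopf algebra. It equals $R\#K$ for an $O$-free connected graded Hopf algebra $R$ in Yetter–Drinfeld modules over $K$. Since $D(K)$ is semisimple, $R_1\cong V'\otimes O$ for some $V'\in\mathcal A$.

Consider the iterated product followed by the iterated coproduct:
$$V'^{\otimes m}\otimes O\longrightarrow R_m\longrightarrow V'^{\otimes m}\otimes O.$$
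By (N), the first map is surjective over $\mathbb F$ and the second is injective. The composite is the quantum symmetrizer of $V'$. It is defined over $k$, so its image $\mathfrak B^m(V')\otimes O$ is saturated. The module $R_m$ lies between this image and its saturation, so it equals the image.

Hence $\mathrm{gr}\,Q=H'\otimes O$ with $H'=\mathfrak B(V')\#K$. The generic fibre shows that $H'\sim H$. The special fibre shows that $H'$ is the associated graded of $Q_0$ for a quasi-bialgebra filtration.

*Step 5: conclusion.* Consider the variety of quasi-bialgebra structures on $k^n$ with a fixed unit and counit. Its $\sim$-classes are constructible. The closure of a class is a union of classes: twisting by a fixed normalized tensor $J$ is a morphism on the open set where $J$ is invertible, and it preserves each class.

The family $Q$ puts $Q_0$ in the closure of the class of $H$. Rescaling a splitting of the filtration in Step 4 puts $H'$ in the closure of the class of $Q_0$. So the classes of $H$ and $Q_0$ have the same closure. Two dense constructible subsets of a variety meet, so $Q_0\sim H$. ∎

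By (Q3) and Propositions 3.2 and 4.1, $P^+=P_{L_H}$ is parabolic. The same argument applies to $H^{*\rm cop}$, whose center is $\mathcal Z$ up to reversal of the braiding. Hence $P^-$ is parabolic too.

## 5. Proof of Theorem B

Every $(\alpha,J)\in\mathrm{TAut}(H)$ preserves the radical filtration $H_{\ge i}$. So its conjugate by $\rho(s)$ tends to a limit $(\mathrm{gr}\,\alpha,J_0)$ as $s\to0$. This gives
$$\mathrm{TAut}(H)=\widetilde U\rtimes\mathrm{TAut}(H)^\rho,\tag{5.1}$$
where $\widetilde U$ is unipotent and $\mathrm{Lie}\,\widetilde U$ has positive $\rho$-weights. Let $U^+$ be the image of $\widetilde U$ in $G$.

Restriction to degree zero is a homomorphism $\mathrm{TAut}(H)^\rho\to\mathrm{TAut}(K)$. Its kernel consists of the graded Hopf automorphisms fixing $K$ pointwise, so it is $\mathrm{Aut}_{\mathcal A}(V)$. By (Q4), $\mathrm{TAut}(K)^0$ consists of inner twisted automorphisms, and these extend to graded inner twisted automorphisms of $H$. So the identity component of $\mathrm{TAut}(H)^\rho$ has image $M$ in $G$.

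The same reasoning applies to $H^*$, which has non-positive degrees in $D$ and gives the same subgroup $M$. We obtain
$$\mathrm{Lie}\,P^\pm=\mathrm{Lie}\,M\oplus\mathfrak u^\pm,\qquad \mathfrak u^+\subset\mathfrak g_{>0},\quad\mathfrak u^-\subset\mathfrak g_{<0}.\tag{5.2}$$

The unipotent radical of $G^0$ lies in every parabolic subgroup, hence in $P^+\cap P^-$. By (5.2) it lies in $M$. Since $M$ is reductive, it is trivial. Thus $G$ is reductive.

Choose a maximal torus of $P^+$ containing the image of $\rho$. It is maximal in $G$, and it lies in $M$ by (5.2). The parabolic $P^+$ contains at least one root from each pair $\pm\gamma$. It contains no root that is negative on $\rho$, so it contains every root that is positive on $\rho$. Its roots vanishing on $\rho$ are the roots of $M$. That set is symmetric, so it includes every root vanishing on $\rho$.

Hence $\mathfrak u^+=\mathfrak g_{>0}$ and $\mathrm{Lie}\,M=\mathfrak g_0$. Likewise $\mathfrak u^-=\mathfrak g_{<0}$. This proves (2), and shows that $T$ is a maximal torus.

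An element of $\mathrm{Aut}_{\mathcal A}(V)$ induces a Hopf automorphism of $D$ fixing $D(K)$ pointwise. It is trivial in $G$ exactly when this automorphism is conjugation by a group-like element. Group-likes of $D$ lie in its coradical $D(K)$. Conjugation by one of them fixes $D(K)$ exactly when it is central in $D(K)$, and it is then the automorphism induced by its action on $V$. This proves (3). In particular the kernel is finite, so $\dim T=\theta$. ∎

## 6. Proof of Theorem C

The argument is a first-order deformation calculation in the spirit of [AKM].

Let $\delta^2=0$. For a normalized Hochschild 2-cocycle $f:H\otimes H\to k$, let $H_f$ be the coalgebra $H[\delta]$ with product
$$a\cdot b=ab+\delta\big(f(a_1,b_1)a_2b_2-a_1b_1f(a_2,b_2)\big).$$
An element of $\mathrm{Lie}\,\mathrm{TAut}(H^*)$ is a pair $(\partial,f)$ such that $1+\delta\partial:H[\delta]\to H_f$ is a Hopf isomorphism. The inner pairs realize exactly the coboundaries $f$. By Theorem B and (Q3), $\mathfrak g_{-d}$ is the space of pairs of degree $-d$ modulo inner pairs.

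If $f=0$, then $\exp\partial$ is an automorphism of $H$. It preserves the radical filtration, hence so does $\partial$. Since $\partial$ lowers degree, $\partial=0$. Therefore
$$\mathfrak g_{-d}\cong\{[f]\in H^2(H,k)_{-d}:\ H_f\text{ is a trivial deformation of }H\}.$$

Let $\widehat H=TV\#K$. Let $\pi:\widehat H\to H$ be the projection, with kernel $\widehat I=IK$. The algebra $\widehat H$ is a tensor algebra over a semisimple algebra, so $H^2(\widehat H,k)=0$. Hence
$$f(\pi a,\pi b)=\xi(ab)-\varepsilon(a)\xi(b)-\xi(a)\varepsilon(b)$$
for a functional $\xi$ on $\widehat H$ supported in degree $d$. Restricting $\xi$ to $I$ gives the standard isomorphism
$$H^2(H,k)_{-d}\cong\mathrm{Hom}_K(\mathrm{Rel}_d,k).$$
Both sides vanish for $d=1$, so assume $d\ge2$.

Define $\psi:\widehat H\to H$, of degree $-d$, by
$$\psi(a)=\xi(a_1)\pi(a_2)-\pi(a_1)\xi(a_2).$$
Substitution shows that $\pi+\delta\psi:\widehat H[\delta]\to H_f$ is a Hopf map. It agrees with $\pi$ on the generators, which have degree at most $1$. So $H_f$ has a trivialization of degree $-d$ exactly when $\psi$ factors through $\pi$, that is, when $\psi(\widehat I)=0$.

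The restriction of $\psi$ to $\widehat I$ is an $\widehat H$-bimodule map, so it suffices to test this condition on $I$. Also
$$\Delta\psi=(\psi\otimes\pi+\pi\otimes\psi)\Delta.\tag{6.1}$$
Clearly $\psi$ vanishes in degrees below $d$. For $r\in I_d$ we have
$$\psi(r)=\xi(r)1-r_{(-1)}\xi(r_{(0)}).$$
So $\psi(I_d)=0$ exactly when $\xi\in\mathrm{Hom}_{\mathcal A}(\mathrm{Rel}_d,k)$.

Suppose now that $m>d$ and that $\psi$ vanishes on $\widehat I$ in degrees below $m$. For $r\in I_m$, equation (6.1) reduces to
$$\Delta\psi(r)=\psi(r)\otimes1+r_{(-1)}\otimes\psi(r_{(0)}).$$
Thus $\psi(r)$ is a primitive element of $\mathfrak B(V)$ of degree $m-d$. For $m=d+1$, this formula and the bimodule property show that $\psi$ induces a morphism $\mathrm{Rel}_{d+1}\to V$ in $\mathcal A$. This defines the last map in Theorem C. For $m>d+1$ we get $\psi(r)=0$, since all primitives of $\mathfrak B(V)$ have degree one.

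By induction, $\psi(\widehat I)=0$ exactly when $\xi$ is a morphism in $\mathcal A$ and the induced map $\mathrm{Rel}_{d+1}\to V$ vanishes. This is the exact sequence, and every step is equivariant for $\mathbb G_m^\theta$. The list of roots follows because $\mathfrak g_0=\mathrm{Lie}\,M$ and the roots of a reductive group come in opposite pairs. ∎

## 7. Proof of Theorem D

We use the following facts from reflection theory [AHS, HS1, HS2, BLS, HW].

Since $\mathfrak B(V)$ is finite-dimensional, its root system $\Sigma$ is finite. The hyperplanes $\beta^\perp$, for $\beta\in\Sigma$, cut $\mathrm{Hom}(\mathbb Z^\theta,\mathbb R)$ into simplicial chambers. Each chamber is the positive cone of a basis of $\mathbb Z^\theta$ consisting of roots.

For an ordered such basis $b=(\beta_1,\dots,\beta_\theta)$, iterated reflection gives a tuple $V^b$ of simple objects with finite-dimensional Nichols algebra. Give $V_i^b$ the degree $\beta_i$. Then the root system of $V^b$ is again $\Sigma$, and partial dualization gives a braided equivalence $\Omega_b:\mathcal Z(V)\to\mathcal Z(V^b)$ intertwining the actions of $\mathbb G_m^\theta$. Fix one $\Omega_b$ for each $b$, and take the identity for the standard basis.

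**Lemma 7.1.** *Let $V,V'\in\mathcal A$ have finite-dimensional Nichols algebras. Grade both by positive integers, and let $\lambda,\lambda'$ be the resulting cocharacters. Let $g:\mathcal Z(V)\to\mathcal Z(V')$ be a braided equivalence with $g\lambda(s)\cong\lambda'(s)g$ for all $s$. Then $g\cong F_{\varphi,\iota}\,u$ for some $\varphi$, $\iota$ and $u\in U^+$.*

*Proof.* *Gradings.* Represent $g$ by a twisted isomorphism. The pairs consisting of $s\in\mathbb G_m$ and a monoidal isomorphism $g\lambda(s)\cong\lambda'(s)g$ form an algebraic group. It is a finite cover of $\mathbb G_m$, so its identity component is $\mathbb G_m$. After multiplying both gradings by a positive integer, $g$ is therefore equivariant. It then lifts to a braided equivalence of the categories of graded modules, commuting with shifts of degree.

Let $\mu(X)$ be the lowest degree of a nonzero graded module. There are finitely many graded simple modules up to shift, so $|\mu(gX)-\mu(X)|$ is bounded. Since $\mu(X^{\otimes r})=r\mu(X)$, it follows that $\mu(gX)=\mu(X)$. So $g$ respects the subcategories $\mathcal Z^{\ge0}$ and $\mathcal Z^{>0}$ of non-negatively and positively graded modules.

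*Recovering $\mathcal A$.* The functor
$$q:\mathcal Z^{\ge0}\to\mathcal A=\mathrm{Rep}\,D(K),\qquad X\mapsto X_0,$$
is exact and monoidal. It is braided, because the terms of the $R$-matrix with a factor of negative degree kill $X_0\otimes Y_0$.

Its right adjoint $\nabla$ is coinduction to $D$ from the Hopf subalgebra generated by $H$ and $K^*$, which acts on objects of $\mathcal A$ through $D(K)$. We have $q\nabla\cong\mathrm{id}$. So $q$ identifies $\mathcal A$ with the Serre quotient $\mathcal Z^{\ge0}/\mathcal Z^{>0}$. Consequently $g$ induces a braided autoequivalence $\varphi_1$ of $\mathcal A$.

Compose $g$ with the inverse of the equivalence $\mathcal Z(\varphi_1^{-1}V')\to\mathcal Z(V')$ defined by $\varphi_1$. This reduces us to the case $\varphi_1=\mathrm{id}$. Then $g$ intertwines the right adjoints $\nabla$ as lax monoidal functors.

*Recovering $H$.* Transitivity of coinduction gives $L_H=\nabla(L_K)$ as algebras. Hence $g(L_H)\cong L_{H'}$, where $H'=\mathfrak B(V')\#K$. By (Q3) and (Q1), $g$ is induced by a twisted isomorphism $H\to H'$.

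As in (5.1), this is an element of $\widetilde U$ followed by a twisted isomorphism that preserves the standard gradings. The latter has its twist in $K\otimes K$. It restricts to a twisted automorphism of $K$, which induces some $\varphi\in\mathrm{Aut}^{\rm br}(\mathcal A)$. In degree one it gives an isomorphism $\iota:\varphi(V)\to V'$. Twisting commutes with bosonization [MO], so the equivalence of centers that it induces is $F_{\varphi,\iota}$. ∎

**Proof of Theorem D.** The listed elements clearly normalize $T$.

Conversely, let $g\in N$. Choose a cocharacter $\lambda$ of $\mathbb G_m^\theta$ in the standard chamber whose conjugate by $g$ is integral and lies in an open chamber. Let $b$ be a basis for that chamber. Lemma 7.1 gives $\Omega_bg\cong F_{\varphi,\iota}u$.

Conjugation by $F_{\varphi,\iota}$ identifies the Levi subgroups $M$ attached to $V$ and $V^b$. Conjugation by $\Omega_bg$ identifies their tori. Hence $uTu^{-1}\subset M$. For $t\in T$ we get $utu^{-1}t^{-1}\in U^+\cap M=1$. So $u$ commutes with $\rho$, which forces $u=1$.

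Now $F_{\varphi,\iota}$ identifies the two tori, so $\iota$ matches their weight spaces in $\varphi(V)$ and $V^b$. After reordering $b$, it is a sum of isomorphisms $\varphi(V_i)\to V_i^b$.

The ordered basis $b$ is determined by $g$, as the image of the standard basis. The class of $\varphi$ is determined too. Indeed, suppose $F_{\varphi,\iota}\cong F_{\varphi',\iota'}$ with the same $b$. The connected group $\mathbb G_m$ acts trivially on the finite set of monoidal isomorphisms between these functors. So any such isomorphism is graded, and it descends to an isomorphism $\varphi\cong\varphi'$ on the Serre quotient.

For fixed $(b,\varphi)$, the choices of $\iota$ form a single $\mathbb G_m^\theta$-orbit. This proves the bijection. The elements centralizing $T$ are those for which $b$ is standard, and for these, composition corresponds to composition of the $\varphi$.

Finally, reflections are defined in terms of the braided category $\mathcal A$. So the tuples $V$ and $\varphi(V)$ have the same root system in their respective bases. Hence the map $\alpha_i\mapsto\beta_i$ preserves $\Sigma$, and with it the stated form. ∎

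## 8. Examples

Suppose that $G^0$ is $\mathrm{PGL}_2$ or $G_2$. These groups have trivial center and no outer automorphisms, so $G=G^0\times Z_G(G^0)$. Theorem D then gives
$$G\cong G^0\times\{\varphi\in\mathrm{Aut}^{\rm br}(\mathcal A):\varphi(V_i)\cong V_i\text{ for all }i\}.\tag{8.1}$$
For $K=k[\mathbb Z/\ell]$, label the simple objects of $\mathcal A$ by pairs $(a,b)\in(\mathbb Z/\ell)^2$. The quadratic form is $\omega^{ab}$, where $\omega$ is a primitive $\ell$-th root of unity.

### Taft algebras

For the Taft algebra $T_\ell$ we may take $V=(1,1)$. The only relation is $x^\ell$, and it is invariant. The root $\ell\alpha_1$ generates $X^*(T)$, so $G^0=\mathrm{PGL}_2$.

An isometry fixing $(1,1)$ sends $(1,0)$ to $(a,b)$ and $(0,1)$ to $(1-a,1-b)$, with $ab=(1-a)(1-b)=0$. Equivalently, $a$ is an idempotent and $b=1-a$. So for every $\ell\ge2$,
$$\mathrm{BQ}(k,T_\ell)\cong\mathrm{PGL}_2(k)\times(\mathbb Z/2)^{s},$$
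where $s$ is the number of primes dividing $\ell$.

### The family in [Fe]

Here $K=k[\mathbb Z/2m]$ and $V_i=(m,d_i)$, with $d_i$ odd and $0<d_i<2m$. The Nichols algebra is the exterior algebra, so $\Sigma=\{\pm\alpha_i\}$. The relation $x_ix_j+x_jx_i$ is invariant exactly when $d_i+d_j=2m$.

The roots are therefore $\alpha_i-\alpha_j$ for $i\neq j$ with $d_i=d_j$, and $\pm(\alpha_i+\alpha_j)$ for $d_i+d_j=2m$. Put $n_a=\#\{i:d_i=a\}$. Then
$$\mathrm{BQ}(k,H(m,n,d))^0\cong\Big(\mathrm{Sp}_{2n_m}\times\prod_{0<a<m}\mathrm{GL}_{n_a+n_{2m-a}}\Big)\Big/C.$$
The finite central subgroup $C$ is generated by $(-1,\dots,-1)$ and $(\omega^{d_1},\dots,\omega^{d_n})$, in the coordinates $\alpha_i$.

The ordered bases $b$ are the signed permutations of the standard basis. An isometry $\varphi$ occurs in Theorem D exactly when it fixes the class of $V\oplus V^*$. It then occurs with $|W|$ bases, where $W$ is the Weyl group of $G^0$. So the number of components of $G$ is the order of the stabilizer of $V\oplus V^*$ in $O((\mathbb Z/2m)^2)$.

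For $m=1$ we recover $\mathrm{PSp}_{2n}$ and two components, as in [BN]. For Sweedler's algebra, the map from $\mathrm{Aut}_{\mathcal A}(V)=k^\times$ has kernel $\{\pm1\}$, as in [VZ]. This differs from the injectivity statement in [Fe, §6.1], whose symmetry hypothesis is checked there only for Yetter–Drinfeld modules coming from an $R$-matrix.

### An exceptional group

Let $K=k[\mathbb Z/3]$ and $V_1=V_2=(1,1)$. The braiding has Cartan type $A_2$, and $\dim H=81$. The minimal relations are the two quantum Serre relations and the cubes of the three root vectors. All have total degree divisible by $3$, so all are invariant. The positive roots of $G^0$ are
$$\alpha_1-\alpha_2,\quad 2\alpha_1+\alpha_2,\quad\alpha_1+2\alpha_2,\quad3\alpha_1,\quad3\alpha_2,\quad3\alpha_1+3\alpha_2.$$
The only connected reductive group of rank two with twelve roots is $G_2$. By (8.1),
$$\mathrm{BQ}(k,H)\cong G_2(k)\times\mathbb Z/2 .$$

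### Fomin–Kirillov algebras

For $r=3,4,5$, the quadratic algebra $\mathrm{FK}_r$ is the finite-dimensional Nichols algebra of a simple Yetter–Drinfeld module $V$ over $kS_r$, supported on the transpositions (see [GG]). Its relations are supported on even permutations, so $\mathrm{Hom}_{\mathcal A}(\mathrm{Rel},V)=0$.

The only invariant relation, up to a scalar, is $\sum_\sigma x_\sigma^2$. The only nontrivial central group-like of $D(kS_r)$ is the sign character, which acts on $V$ by $-1$. So the root $2\alpha_1$ generates $X^*(T)$, and
$$\mathrm{BQ}(k,\mathrm{FK}_r\#kS_r)\cong\mathrm{PGL}_2(k)\times\mathrm{Stab}_{\mathrm{Aut}^{\rm br}(\mathcal A)}(V).$$
For $r=3$ the second factor is $\mathbb Z/2$. Indeed $\mathrm{Aut}^{\rm br}(\mathcal A)=\mathbb Z/2$ by [NR], and $V$ is the only simple object with its dimension and twist.

### A consequence for Nichols algebras

Root spaces of a reductive group are one-dimensional, and its root system is reduced. Theorems B and C therefore constrain presentations of Nichols algebras, without any use of classification.

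**Corollary F.** *Let $\mathfrak B(V)$ be finite-dimensional with $\mathrm{Hom}_{\mathcal A}(\mathrm{Rel},V)=0$. Then the unit object occurs at most once in each $\mathbb Z^\theta$-degree of $\mathrm{Rel}$, and no two degrees in which it occurs are proportional. If $V$ is simple, there is at most one invariant minimal relation up to a scalar.*
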